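\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frs}{\mathfrak{s}}
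\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}

\title{Smooth images of primitive and spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M17, 14M27, 14L30, 14E20}
\keywords{Lazarsfeld's problem, almost homogeneous, spherical, minimal rational curve}

\begin{document}

\begin{abstract}
Suppose that a connected linear algebraic group acts primitively on a normal complete variety. We prove that every surjection from this variety onto a projective manifold, other than a projective space, is equivariant. This extends the solution of Lazarsfeld's problem from flag varieties of Picard number one to, for instance, all equivariant compactifications of simple groups. We also prove that a smooth projective image of a complete spherical variety is spherical whenever it has a family of minimal rational curves without first integrals.
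\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Every projective variety maps finitely onto a projective space, but a variety with many symmetries tends to have few other smooth images. The first result of this kind is due to Lazarsfeld \cite{Laz84}: a positive-dimensional projective manifold which is an image of $\PP^n$ is itself $\PP^n$. He asked what happens when $\PP^n$ is replaced by $G/P$, where $P$ is a maximal parabolic subgroup. Following work of Paranjape and Srinivas \cite{PS89} and others, Hwang and Mok \cite{HM99} showed that the only smooth images are $G/P$ itself and projective space.

The same problem makes sense for the other maximal subgroups of $G$, once the homogeneous space is compactified. Let $G$ be a connected linear algebraic group over $\CC$. We call a normal complete $G$-variety \emph{almost homogeneous} if it has a dense orbit $G/H$. We call it \emph{primitive} if, in addition, no closed subgroup $H'\supseteq H^\circ$ satisfies $\dim H<\dim H'<\dim G$. Besides the varieties $G/P$ above, examples include all normal equivariant compactifications of simple groups and of irreducible non-Hermitian symmetric spaces.

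\begin{question}[Lazarsfeld's problem for primitive varieties]\label{q:lazarsfeld}
Let $f:X\to Y$ be a surjective morphism from a primitive $G$-variety onto a smooth projective variety. If $Y$ is not a projective space, must $f$ be equivariant for an action of $G$ on $Y$?
\end{question}

The earlier results that we know of assume either that $X$ is homogeneous or that $Y$ has Picard number one. Lau \cite{Lau09} treated homogeneous sources of higher Picard number. For Fano targets of Picard number one, Hwang and Mok \cite{HM04} showed that vector fields on $X$ descend to $Y$ when the varieties of minimal rational tangents of $Y$ are not linear. The linear case was studied under additional hypotheses in \cite{HM03,Hwa07,HN11}. Occhetta and Wi\'sniewski \cite{OW02} proved that a smooth projective image of a complete toric variety is a projective space if its Picard number is one.

A primitive variety can be singular, and its smooth images can have arbitrarily large Picard number and need not be Fano. Our first theorem answers the question in this generality.

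\begin{theorem}[Smooth images of primitive varieties]\label{thm:primitive}
Let $X$ be a primitive $G$-variety, and let $f:X\to Y$ be a surjective morphism onto a smooth projective variety. Then $Y$ is a projective space, or there is an action of $G$ on $Y$ for which $f$ is equivariant.
\end{theorem}

\begin{remark}
Neither primitivity nor smoothness can be omitted. If $Q$ is a smooth quadric threefold, then a double cover $Q\to\PP^3$ gives a map $Q\times Q\to Q\times\PP^3$ which is not equivariant for $\mathrm{SO}_5\times \mathrm{SO}_5$. The quotient map from $\PP^2$ onto the singular surface $\PP(1,1,2)$ is not equivariant for $\mathrm{SL}_3$.
\end{remark}

\subsection{Descent of reductive group actions}

When $G$ is reductive, primitivity can be traded for a condition on the rational curves of $Y$. To state it, we need some terminology; see \cite{Kol96,Hwa01} for background.

A \emph{minimal family} on a smooth projective variety $Y$ is an irreducible component $\calK$ of the space of rational curves on $Y$ whose members through a general point $y$ form a non-empty complete family. Every uniruled $Y$ has one. The closure of the set of tangent directions at $y$ of these members is the \emph{variety of minimal rational tangents} $\calC_y\subseteq\PP(T_yY)$.

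\begin{definition}[Linear/first integral]
A minimal family $\calK$ is \emph{linear} if $\calC_y$ is a finite union of linear subspaces for general $y$. A \emph{first integral} of $\calK$ is a non-constant rational function on $Y$ which is constant on a general member of $\calK$.
\end{definition}

Recall that, for reductive $G$, a normal $G$-variety is \emph{spherical} if a Borel subgroup has a dense orbit in it.

\begin{theorem}[Descent of reductive group actions]\label{thm:descent}
Let $G$ be reductive, let $X$ be an almost homogeneous $G$-variety with dense orbit $G/H$, and let $f:X\to Y$ be a surjective morphism onto a smooth projective variety. Suppose that $Y$ has a minimal family $\calK$ without first integrals.
\begin{enumerate}
\item If $\calK$ is not linear, then a connected finite cover of $G$ acts on $Y$ with a dense orbit, and the isotropy algebra of some point of this orbit contains $\Lie H$.
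\item If $\calK$ is linear and $X$ is spherical, then $Y$ is a projective space.
\end{enumerate}
In particular, if $X$ is spherical, then so is $Y$.
\end{theorem}

Here is the idea behind both theorems. Pushing forward the vector fields of $G$ gives multivalued vector fields on $Y$, which become single-valued on a Galois cover $W\to Y$. The branch divisors of this cover are of two kinds. Those which meet a general member of $\calK$ force $\calK$ to be linear. This part adapts the method of Hwang and Mok \cite{HM03,HM04,Hwa07}.

The divisors which miss a general member do not occur in Picard number one. We show that their preimages are $G$-stable. It follows that a cover of $G$ acts on $W$, and that the Galois group commutes with this action up to unipotent automorphisms. Here we use that the Galois group is generated by inertia groups. A similar use of a Galois closure appears in the recent proofs by Liu \cite{Liu26} and Xu \cite{Xu26} that normal finite images of smooth varieties have quotient singularities.

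\subsection{Open questions}

We do not settle the case of an arbitrary spherical source. The following question extends the conjecture of \cite{OW02} on toric varieties.

\begin{question}\label{q:spherical}
Is every smooth projective image of a complete spherical variety spherical?
\end{question}

By Theorem \ref{thm:descent}, every minimal family on a counterexample would have a first integral. The first integrals define a rational fibration, but the natural models of its base may be singular, which prevents an induction. This suggests studying singular targets as well.

\begin{question}
Is every normal projective image of a primitive $G$-variety a finite quotient of a weighted projective space or of a primitive $G$-variety?
\end{question}

For images of $\PP^n$, this follows from \cite[Theorem 1.7]{Liu26}.

\subsection{Fixed notation}\label{subsec:notation}

We work over $\CC$, and varieties are irreducible. Throughout, $G$ is a connected linear algebraic group with Lie algebra $\frg$, and $X$ is an almost homogeneous $G$-variety with dense orbit $G/H$. We fix a surjective morphism $f:X\to Y$ onto a smooth projective variety of dimension $n>0$. Since $Y$ is unirational, it is uniruled and simply connected.

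The group $G$ acts compatibly on the Stein factorization of $f$ by Blanchard's lemma \cite[Proposition 4.2.1]{BSU13}. It also acts on the normalization of $X$ in the function field of $G/H^\circ$. Performing these two replacements in turn preserves primitivity and sphericity, and it suffices to prove our theorems afterwards. So, until the theorems have been proved, \emph{we assume that $f$ is finite and $H$ is connected}.

Let $K:=\CC(Y)$, and fix an algebraic closure $\Kbar$ of $\CC(X)$, so that $K\subseteq\CC(X)\subseteq\Kbar$. All subfields are assumed to contain $\CC$. Derivations extend uniquely to algebraic extensions, so we view each $\xi\in\frg$ as a derivation of $\Kbar$.

We write $\kappa(\Delta)$ for the Iitaka dimension of a Cartier divisor $\Delta$, and $R_u(A)$ for the unipotent radical of a linear algebraic group $A$. Note that $\kappa(f^*\Delta)=\kappa(\Delta)$, and that $G$ acts trivially on $\Pic(X)$.

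\section{Preliminaries}\label{sec:prelim}

We collect the facts that we need on rational curves, group actions and valuations, and then construct the cover $W$.

\subsection{Minimal rational curves}\label{subsec:curves}

Let $\calK$ be a minimal family on $Y$. Let $C$ be a general member, with normalization $\nu:\PP^1\to Y$, and let $y\in Y$ be a general point.

\begin{enumerate}
\item[(M1)] The curve $C$ avoids any given subset of codimension at least two. For some $1\le k\le n$ we have
\[
\nu^*T_Y\cong\calO(2)\oplus\calO(1)^{k-1}\oplus\calO^{n-k}.
\]
See \cite[II.3.7 and IV.2.9]{Kol96}. We write $T_C^+$ for the subbundle $\calO(2)\oplus\calO(1)^{k-1}$.

\item[(M2)] A general point of any component of $\calC_y$ is the direction of a member $C$ as in (M1). The tangent space to the affine cone over $\calC_y$ along this direction is the fibre of $T_C^+$ at $y$ \cite[Section 1]{Hwa01}.

\item[(M3)] The normalization of $\calC_y$ is smooth. This combines the finiteness \cite{Keb02} and the birationality \cite{HM04} of the tangent map.

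\item[(M4)] If $\calK$ is linear, then there are a $\PP^k$-bundle $U\to T$ and a dominant quasi-finite morphism $q:U\to Y$ which sends general lines in the fibres birationally onto general members of $\calK$. See \cite[Section 3]{Ara06}, and also \cite{Hwa07}.
\end{enumerate}

In (M4), we may shrink $T$ so that it is smooth and affine and $q$ is \'etale. Indeed, a line in a fibre has anticanonical degree $k+1$ in $U$, and so does its image in $Y$. Hence the ramification divisor of $q$ misses a general fibre. In particular, if $k=n$, then $Y\cong\PP^n$ because $Y$ is simply connected.

\subsection{From vector fields to group actions}

The next two lemmas let us pass from $\frg$ to $G$.

\begin{lemma}\label{lem:integrate}
Let $h:Z\to Z'$ be a dominant morphism from a $G$-variety to a projective variety. Suppose that the vector field of each $\xi\in\frg$ descends to a global vector field on $Z'$. Then $G$ acts on $Z'$ so that $h$ is equivariant.
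\end{lemma}

\begin{proof}
Consider the closed subgroup
\[
\{(g,a): h\circ g=a\circ h\}\subseteq G\times\Aut^\circ(Z').
\]
It contains the one-parameter subgroup generated by any $\xi\in\frg$ together with its descent, so it surjects onto $G$. The projection to $G$ is injective because $h$ is dominant. Thus this subgroup is the graph of a homomorphism of algebraic groups.
\end{proof}

\begin{lemma}[Stable subfields]\label{lem:subfields}
Let $E\subseteq\Kbar$ be an algebraically closed subfield with $\frg(E)\subseteq E$. Then $E\cap\CC(X)=\CC(G/H')$ for a connected closed subgroup $H'\supseteq H$, and $E$ is algebraic over this field. In particular, if $X$ is primitive, then every $\frg$-stable subfield of $\Kbar$ has transcendence degree $0$ or $n$.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_r$ be a transcendence basis of $E$. Choosing branches near a general point $x\in G/H$, we obtain a holomorphic submersion $t$ from a small ball to $\CC^r$. Each $\xi(t_i)$ is algebraic over $\CC(t_1,\dots,t_r)$, so the local flows of $\frg$ preserve the distribution $\ker dt$. Therefore the connected group $G_x$ preserves $\ker d_xt$. This subspace thus extends to a $G$-invariant algebraic subbundle $\calF\subseteq T_{G/H}$, and $\calF$ agrees with $\ker dt$ near $x$.

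It follows that $E$ is the subfield of $\Kbar$ killed by the rational sections of $\calF$. So $E$ is stable under $\Gal(\Kbar/\CC(X))$, and hence algebraic over $E\cap\CC(X)$. The latter is a $G$-stable subfield of $\CC(G/H)$, so it has the form $\CC(G/H')$. It is algebraically closed in $\CC(G/H)$ and $H$ is connected, so $H'$ is connected.

For the last statement, note that the algebraic closure of a $\frg$-stable subfield is $\frg$-stable.
\end{proof}

\subsection{Valuations}\label{subsec:valuations}

Let $w$ be a valuation of $\Kbar$ which extends the valuation of a prime divisor of $Y$. Since $f$ is finite, the centre of $w$ on $X$ is a prime divisor. We write $r_w(E)$ for the residue field of $w$ on a subfield $E$.

The \emph{inertia group} of $w$ consists of those $\tau\in\Gal(\Kbar/K)$ which preserve $w$ and act trivially on $r_w(\Kbar)$. It fixes pointwise every finite extension of $K$ which is unramified at $w$. For $\tau$ in this group and $a\in\Kbar^\times$, the residue of $\tau(a)/a$ is a root of unity, because a power of $a$ is the product of an element of $K$ and a $w$-unit.

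Since $Y$ is smooth and simply connected, purity of the branch locus gives the following.
\begin{enumerate}
\item[(I)] The Galois group of every finite Galois extension of $K$ is generated by the images of the inertia groups of such valuations $w$.
\end{enumerate}

Now suppose that $G$ is reductive with Borel subgroup $B$. For a field $F$ with a $G$-action, let $F^{(B)}$ be the multiplicative group of $B$-eigenfunctions. Let $v$ be a $G$-invariant discrete valuation of $F=\CC(G/H')$, where $G/H'$ is spherical. We use two standard facts from \cite[Section 1]{Kno91} and \cite[Section 19]{Tim11}.
\begin{enumerate}
\item[(V1)] If $v$ is non-trivial, then it is non-trivial on $F^{(B)}$.
\item[(V2)] Every element of $r_v(F)^{(B)}$ has a positive power which is the residue of an element of $F^{(B)}$.
\end{enumerate}

\subsection{The cover attached to the vector fields}\label{subsec:cover}

The group $\Gal(\Kbar/K)$ acts on the derivations of $\Kbar$ by conjugation. Let $\frs$ be the $\CC$-span of all conjugates of all $\xi\in\frg$. The action on $\frs$ factors through a faithful action of a finite group $\Gamma=\Gal(L/K)$. Explicitly, $L$ is generated over $K$ by the elements $\sigma(a)$ with $\sigma\in\frs$ and $a\in K$. In particular, $\frs$ preserves $L$. Let
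\[
p:W\longrightarrow Y=W/\Gamma
\]
be the normalization of $Y$ in $L$.

If $Y_0\subseteq Y$ is affine and open, then each $\xi\in\frg$ preserves $\CC[f^{-1}(Y_0)]$, which is integral over $\CC[Y_0]$. Hence every $\sigma\in\frs$ sends $\CC[Y_0]$ to elements integral over $\CC[Y_0]$. In other words,
\begin{equation}\label{eq:nopoles}
\frs\subseteq H^0(W,p^*T_Y).
\end{equation}
In these terms, $\gamma\in\Gamma$ acts by $(\gamma\sigma)(z)=\sigma(\gamma^{-1}z)\in T_{p(z)}Y$ for $z\in W$.

\begin{remark}\label{rem:trivial}
If $\Gamma$ is trivial, then \eqref{eq:nopoles} and Lemma \ref{lem:integrate} show that $f$ is equivariant for an action of $G$ on $Y$.
\end{remark}

\section{Main results}\label{sec:main}

We now prove Theorems \ref{thm:primitive} and \ref{thm:descent}. Fix a minimal family $\calK$ on $Y$ with general member $C$. We first examine the two kinds of branch divisors of $p$, and then the linear families.

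\begin{proposition}[Branch divisors which meet the curves]\label{prop:meet}
If some component $\Delta$ of the branch divisor of $p$ satisfies $\Delta\cdot C>0$, then $\calK$ is linear.
\end{proposition}

\begin{proof}
For each $\tau\in\Gamma\setminus\{1\}$, choose $\sigma_\tau\in\frs$ such that $\rho_\tau:=\tau\sigma_\tau-\sigma_\tau$ is non-zero. The section $\rho_\tau$ of $p^*T_Y$ vanishes at every fixed point of $\tau$.

Let $C'$ be the reduced fibre product of $\nu:\PP^1\to Y$ and $p$. Since $C$ meets $\Delta$, some point of $C'$ is fixed by some $\tau\neq1$. Let $C_0$ be the connected component of $C'$ containing this point. The group $\Gamma$ is transitive on the fibres of $C'\to\PP^1$, so the images of the connected components are pairwise equal or disjoint. Hence $C_0$ surjects onto $\PP^1$.

By \eqref{eq:nopoles} and (M1), $\rho_\tau$ induces a section over $C_0$ of the pull-back of the trivial bundle $\nu^*T_Y/T_C^+$. This section is constant and vanishes at a point, so it is zero. Thus, at every point $y$ of $C$, the fibre of $T_C^+$ contains one of the vectors
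\[
\rho_\tau(z)\in T_yY,\qquad \tau\in\Gamma\setminus\{1\},\quad z\in p^{-1}(y).
\]
There are finitely many of these vectors, they do not depend on $C$, and they are all non-zero when $y$ is general.

Fix a general $y$ and a component $\calC$ of $\calC_y$. By (M2) and irreducibility, one of these vectors, say $e$, is tangent to the affine cone over $\calC$ at all of its smooth points. This cone is therefore invariant under translation by $\CC e$. So $\calC$ is either the point $[e]$ or a projective cone with vertex $[e]$.

As in \cite{HM04}, smoothness of the normalization now forces linearity. Removing a hyperplane which misses $[e]$ turns $\calC$ into an affine cone $Z$. By (M3), the normalization of $Z$ is the spectrum of a regular positively graded ring, that is, of a weighted polynomial ring. The coordinates of $Z$ pull back to elements of degree one whose only common zero is the origin. So all variables have degree one, and these elements span the space of linear forms. Hence $Z$ is a linear subspace.
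\end{proof}

\begin{proposition}[Branch divisors which do not move]\label{prop:rigid}
Suppose that $\kappa(\Delta)=0$ for every component $\Delta$ of the branch divisor of $p$. Let $D_W\subseteq W$ be the reduced preimage of the branch divisor, and let $A$ be the identity component of the group of automorphisms of $W$ which preserve $D_W$. Then:
\begin{enumerate}
\item $\frs\subseteq\Lie A$.
\item The action of $\frg$ on $W$ integrates to a homomorphism $\widetilde G\to A$ from a connected finite cover of $G$. The group $\widetilde G$ has a dense orbit in $W$, which contains a point with isotropy algebra $\frh:=\Lie H$.
\item $A$ is linear, and $\Gamma$ acts trivially on $A/R_u(A)$ by conjugation.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): Let $\Delta$ be a branch component. The divisor $f^*\Delta$ is the only member of its linear system, so it is $G$-stable, and so is each of its components. Hence every $\xi\in\frg$ is logarithmic along these components. In characteristic zero, a logarithmic derivation of a discretely valued field remains logarithmic on each finite extension. Therefore
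\[
w(\xi(a))\ge w(a)
\]
for all $a\in\Kbar$ and all valuations $w$ of $\Kbar$ lying over $\Delta$. This set of valuations is stable under $\Gal(\Kbar/K)$, so the same inequality holds for every $\sigma\in\frs$ in place of $\xi$.

Thus $\sigma$ is regular and tangent to $D_W$ at the generic points of $D_W$. Away from $D_W$ the map $p$ is \'etale, so $\sigma$ is regular there by \eqref{eq:nopoles}. Since $W$ is normal, $\sigma$ is a global vector field which preserves the ideal of $D_W$.

(2): The dense orbit $G/H$ misses the $G$-stable divisors $f^*\Delta$. Hence the component $Z$ of $(G/H)\times_YW$ with function field $\CC(X)L$ is a connected finite \'etale cover of $G/H$. Such a cover is homogeneous under a connected finite cover $\widetilde G$ of $G$. By (1), Lemma \ref{lem:integrate} applies to the quasi-finite dominant morphism $Z\to W$, which proves (2).

(3): By (2), the normal projective variety $W$ is unirational. So $A$ preserves the class of an ample line bundle and is linear. The group $\Gamma$ preserves $D_W$, so it normalizes $A$.

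Let $D$ be a component of $D_W$, and let $D^\circ\subseteq D$ be the dense open subset where both $W$ and $D$ are smooth. Let $N_D\subseteq A$ be the closed normal subgroup which acts trivially on $D^\circ$ and on its normal bundle. At a point $z\in D^\circ$, the group $N_D$ acts unipotently on $T_zW$. A semisimple element of $N_D$ therefore acts trivially on $T_zW$, hence on every infinitesimal neighbourhood of $z$, hence on $W$. Thus $N_D$ is unipotent, and $N_D\subseteq R_u(A)$.

If $\tau\in\Gamma$ lies in the inertia group of $D$, then it fixes $D$ pointwise and acts on the normal bundle of $D^\circ$ by a constant root of unity. So $\tau a\tau^{-1}a^{-1}\in N_D$ for all $a\in A$. By (I), such elements $\tau$ generate $\Gamma$.
\end{proof}

Next, suppose that $\calK$ is linear, and let $Y\xleftarrow{\,q\,}U\to T$ be as in Section \ref{subsec:curves}. There are finitely many $K$-embeddings $\CC(U)\to\Kbar$. Let
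\[
E_1,\dots,E_m\subseteq\Kbar
\]
be the distinct algebraic closures of the images of $\CC(T)$ under these embeddings. They have transcendence degree $n-k$, and $\Gal(\Kbar/K)$ permutes them transitively.

\begin{lemma}\label{lem:linear}
Each $E_i$ is $\frg$-stable.
\end{lemma}

\begin{proof}
Fix an embedding which gives $E_i$, and let $U'$ be the normalization of $U$ in $\CC(U)L$. Since $q$ is \'etale, \eqref{eq:nopoles} shows that each $\xi\in\frg$ is a regular section of the pull-back of $T_U$ to $U'$. So $\xi(t)$ is a regular function on $U'$ for every $t\in\CC[T]$. The morphism $U'\to T$ is proper, so $\xi(t)$ is integral over $\CC[T]$. Hence $\xi(\CC(T))\subseteq E_i$, which implies $\xi(E_i)\subseteq E_i$.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem \ref{thm:primitive}}}]
Suppose first that $\calK$ is linear. By Lemmas \ref{lem:linear} and \ref{lem:subfields}, the number $n-k$ is $0$ or $n$. Since $k\ge1$, we have $k=n$, and so $Y\cong\PP^n$.

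Now suppose that $\calK$ is not linear. By Remark \ref{rem:trivial}, it suffices to show that $\Gamma$ is trivial. Let $\Delta$ be a branch component of $p$. Proposition \ref{prop:meet} gives $\Delta\cdot C=0$, so $\Delta$ is not big. The ratios of sections of the multiples of $f^*\Delta$ form a $G$-stable subfield of $\CC(X)$ of transcendence degree $\kappa(\Delta)<n$. By Lemma \ref{lem:subfields} we get $\kappa(\Delta)=0$, so Proposition \ref{prop:rigid} applies.

Assume that $\Gamma$ is non-trivial. It acts faithfully on $\frs\subseteq\Lie A$ and trivially on $A/R_u(A)$, so $R_u(A)$ is non-trivial. The centre $V$ of $R_u(A)$ is then a non-zero vector group which is normalized by $A$ and by $\Gamma$. The field of invariants $L^V$ is $\frg$-stable and has transcendence degree less than $n$, so it equals $\CC$ by Lemma \ref{lem:subfields}. By Rosenlicht's theorem, $V$ has a dense orbit $\Omega\subseteq W$.

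Since $V$ is commutative and acts faithfully, $\Omega$ is an affine space with translation group $V$. The finite group $\Gamma$ normalizes $V$, so it preserves $\Omega$ and acts on it by affine transformations. It therefore has a fixed point in $\Omega$. On the other hand, $\Omega$ is disjoint from the $A$-stable divisor $D_W$, and $\Gamma$ acts freely on $W\setminus D_W$. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem \ref{thm:descent}}}]
We begin with (1). By Proposition \ref{prop:meet}, each branch component $\Delta$ of $p$ has $\Delta\cdot C=0$. A ratio of two sections of a multiple of $\Delta$ is then constant on $C$. There are no first integrals, so $\kappa(\Delta)=0$, and Proposition \ref{prop:rigid} applies.

Let $A^\Gamma$ be the subgroup of $A$ which commutes with $\Gamma$. By averaging over $\Gamma$, we see that $\Lie A^\Gamma=(\Lie A)^\Gamma$ surjects onto the Lie algebra of $A/R_u(A)$. Hence a Levi subgroup $M$ of $(A^\Gamma)^\circ$ is a Levi subgroup of $A$. By Mostow's theorem, the image of the reductive group $\widetilde G$ is conjugate in $A$ to a subgroup of $M$. The conjugated action of $\widetilde G$ still has a dense orbit containing a point with isotropy algebra $\frh$. It commutes with $\Gamma$, so it descends to $Y=W/\Gamma$. This proves (1).

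We now prove (2). Let $X$ be spherical, and let $\calK$ be linear with $k<n$. We will construct a first integral. By Lemmas \ref{lem:linear} and \ref{lem:subfields}, the field $E_i$ is algebraic over
\[
F_i:=E_i\cap\CC(X)=\CC(G/H_i)
\]
for a connected closed subgroup $H_i\supseteq H$. Let $w$ be a valuation of $\Kbar$ over a prime divisor of $Y$, and let $D\subseteq X$ be its centre. Suppose that an element $\tau$ of the inertia group of $w$ satisfies $\tau(E_i)=E_j$ with $i\ne j$.

\smallskip
\noindent\emph{Step 1: $w$ is non-trivial on $F_i$ and on $F_j$.} Choose an embedding of $\CC(U)$ which gives $E_i$. If $w$ were trivial on $\CC(T)$, then it would have a centre on $U$, because $U\to T$ is proper. As $q$ is \'etale, the extension $\CC(U)/K$ would be unramified at $w$. Then $\tau$ would fix $\CC(U)$, contradicting $\tau(E_i)\ne E_i$. So $w$ is non-trivial on $E_i$, and hence on $E_j=\tau(E_i)$. These fields are algebraic over $F_i$ and $F_j$, respectively.

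\smallskip
\noindent\emph{Step 2: $D$ is $G$-stable.} Suppose instead that $D$ meets $G/H$. The projections of $G/H$ to $G/H_i$ and $G/H_j$ are smooth with connected fibres. By Step 1, $D\cap(G/H)$ is the preimage of a prime divisor $D_i\subseteq G/H_i$, and also of a prime divisor $D_j\subseteq G/H_j$.

Since $\tau$ acts trivially on residues, $r_w(E_i)=r_w(E_j)$. So the subfields $\CC(D_i)$ and $\CC(D_j)$ of $\CC(D)$ have the same algebraic closure. The fibres of the two projections through a general point $gH\in D$ therefore coincide, which means that $gH_i=gH_j$. This gives $E_i=E_j$, a contradiction.

\smallskip
\noindent\emph{Step 3: $F_i^{(B)}=F_j^{(B)}$, and this group contains a non-constant function.} By Step 2, the restriction of $w$ to $\CC(X)$ is $G$-invariant. By Step 1 and (V1), there is some $b\in F_j^{(B)}$ with $w(b)\neq0$. Given $a\in F_i^{(B)}$, choose integers $r>0$ and $s$ such that $c:=a^rb^s$ has $w(c)=0$. Let $\chi$ be the weight of $c$.

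The residue $\bar c\in\CC(D)$ is a $B$-eigenfunction of weight $\chi$. Up to a root of unity, it equals the residue of $\tau(a)^rb^s\in E_j$. So $\bar c$ is algebraic over the $G$-stable subfield $r_w(F_j)\subseteq\CC(D)$. The constant term of its minimal polynomial is a $B$-eigenfunction in $r_w(F_j)$ whose weight is a positive multiple of $\chi$. By (V2), the field $F_j$ contains a $B$-eigenfunction of weight $N\chi$ for some $N>0$.

Since $X$ is spherical, a $B$-eigenfunction in $\CC(X)$ is determined up to a scalar by its weight. Thus $c^N\in F_j$, and so $a\in E_j\cap\CC(X)=F_j$. The reverse inclusion follows by using $\tau^{-1}$.

\smallskip
\noindent\emph{Step 4: A first integral.} Let $E_0:=E_1\cap\dots\cap E_m$. If $m=1$, then $E_0\ne\CC$ because $k<n$. If $m>1$, then by (I) any two of the $E_i$ are linked by a sequence of inertia elements. By Step 3, all the groups $F_i^{(B)}$ coincide, and again $E_0\ne\CC$.

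The field $E_0$ is stable under $\Gal(\Kbar/K)$, so it is algebraic over $E_0\cap K$. Hence there is a non-constant $t\in E_0\cap K$. The function $q^*t$ is algebraic over $\CC(T)$, so it is constant on a general fibre of $U\to T$. Thus $t$ is a first integral of $\calK$, contrary to our hypothesis. We conclude that $k=n$ and $Y\cong\PP^n$, which proves (2).

\smallskip
Finally, suppose that $X$ is spherical. Then $\frh+\mathfrak b=\frg$ for some Borel subalgebra $\mathfrak b$, so the action in (1) is spherical. A projective space is spherical as well.
\end{proof}

In what follows, we drop the assumptions that $f$ is finite and $H$ is connected.

\begin{example}[Simple groups]
Let $S$ be a connected simple algebraic group, and let $X$ be a normal complete $(S\times S)$-equivariant compactification of $S$. The diagonal is a maximal subalgebra of $\Lie(S\times S)$, so $X$ is primitive. The proper closed subgroups of $S\times S$ which contain the diagonal are obtained by adjoining central elements. By Theorem \ref{thm:primitive}, every smooth projective image of $X$ is therefore a projective space or an equivariant compactification of $S/Z$ for a central subgroup $Z\subseteq S$.
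\end{example}

The hypothesis of Theorem \ref{thm:descent} can often be verified on the source, which gives the following cases of Question \ref{q:spherical}.

\begin{corollary}
Let $X$ be a complete spherical variety on which every effective Cartier divisor has Iitaka dimension $0$ or $\dim X$. Then every smooth projective image of $X$ is spherical. This applies to all complete embeddings of a spherical homogeneous space $G/H$ which has no equivariant map onto a homogeneous space of smaller positive dimension.
\end{corollary}

\begin{proof}
Let $Y$ be a smooth projective image of positive dimension. Suppose that a minimal family on $Y$ has a first integral $t$, and let $\Delta$ be the divisor of poles of $t$. By (M1), a general member $C$ avoids the indeterminacy locus of $t$, so $\Delta\cdot C=0$. Thus $0<\kappa(\Delta)<\dim Y$, and the pull-back of $\Delta$ contradicts the hypothesis on $X$. So Theorem \ref{thm:descent} applies. The last statement holds because the rational map defined by a complete linear system on $X$ is $G$-equivariant.
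\end{proof}

We end with an application to self-maps. For flag varieties, this is due to Paranjape and Srinivas \cite{PS89}; see \cite{HN11} for related results in Picard number one.

\begin{corollary}
Let $Y$ be a smooth projective primitive variety which is not a projective space. Then every surjective endomorphism $f$ of $Y$ is an automorphism.
\end{corollary}

\begin{proof}
We may replace $G$ by the linear group $\Aut^\circ(Y)$, whose action is still primitive by Lemma \ref{lem:subfields}. By Theorem \ref{thm:primitive}, there is a homomorphism $\varphi:G\to G$ with $f(gy)=\varphi(g)f(y)$. A surjective endomorphism of a projective variety is finite, so $\varphi$ has finite kernel and is surjective. Hence $f$ restricts to a covering map of degree $\deg f$ from the dense orbit $G/H$ to itself.

Since $Y\not\cong\PP^1$, we have $\dim Y\ge2$. By primitivity, no non-trivial character of $G$ is trivial on $H^\circ$, so $\pi_1(G/H)$ is finite. Therefore $\deg f=1$, and $f$ is an isomorphism because $Y$ is normal.
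\end{proof}

\end{document}
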